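\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\mang}{{\measuredangle}}
\newcommand{\wt}[1]{{\widetilde{#1}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{propo}[theorem]{Proposition}

\numberwithin{equation}{section}

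\title{Square functions and rectifiability for general measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $0<n<d$ be integers and $\theta_\mu(x,r)=r^{-n}\mu(B(x,r))$. We prove that every finite Borel measure $\mu$ in $\R^d$ satisfies
$$
\int\!\!\int_0^\infty|\theta_\mu(x,r)-\theta_\mu(x,2r)|^2\,\frac{dr}r\,d\mu
\approx\int\sup_{r>0}\theta_\mu^2\,d\mu+\int\!\!\int_0^\infty\beta_\mu^2\,\theta_\mu\,\frac{dr}r\,d\mu,
$$
where $\beta_\mu$ is the $L^2$ Jones coefficient. No growth, doubling or density condition is assumed. A pointwise version is also obtained. In particular, a Radon measure is $n$-rectifiable if and only if, almost everywhere, its upper density is positive and its density square function is finite. For $n>1$ this answers a question of Tolsa.
\end{abstract}

\maketitle

\section{Introduction}

Let $0<n<d$ be integers. A Radon measure $\mu$ in $\R^d$ is $n$-rectifiable if it is absolutely continuous with respect to $\HH^n$ and vanishes off a countable union of Lipschitz images of $\R^n$. We write
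$$\theta_\mu(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad \Delta_\mu(x,r)=\theta_\mu(x,r)-\theta_\mu(x,2r),$$
where balls are open, and we denote by $\Theta^*(x,\mu)$ and $\Theta_*(x,\mu)$ the upper and lower limits of $\theta_\mu(x,r)$ as $r\to0$. By Preiss' theorem \cite{Pr}, $\mu$ is $n$-rectifiable precisely when these two densities agree and are positive and finite $\mu$-a.e. The measure is $n$-AD-regular if $\theta_\mu(x,r)$ is bounded above and below for $x\in\supp\mu$ and $0<r\le\operatorname{diam}(\supp\mu)$.

Chousionis, Garnett, Le and Tolsa \cite{CGLT} found a quantitative counterpart of Preiss' theorem. They proved that an $n$-AD-regular measure is uniformly $n$-rectifiable, in the sense of David and Semmes \cite{DS}, if and only if $|\Delta_\mu(x,r)|^2\,d\mu(x)\frac{dr}r$ is a Carleson measure. The regularity assumption was later relaxed in two ways. Tolsa and Toro \cite{TT} showed that if $0<\Theta_*\le\Theta^*<\infty$ $\mu$-a.e., then $\mu$ is $n$-rectifiable if and only if
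\begin{equation}\label{sq}
\int_0^1|\Delta_\mu(x,r)|^2\,\frac{dr}r<\infty
\end{equation}
for $\mu$-a.e.\ $x$. For $n=1$, Tolsa \cite{To3} obtained the same conclusion assuming only that $\Theta^*>0$ a.e., and he used the square function to describe the planar measures with $L^2$-bounded Cauchy transform. His proof relies on measures carried by approximating curves, and he left open the case $n>1$. As far as we know, the characterizations available for $n>1$, including the recent variants in \cite{Le}, all assume that the lower density is positive. For non-integer dimensions, see \cite{CPT}.

In this paper we remove these hypotheses in all dimensions and codimensions. Set
$$\cM\mu(x)=\sup_{r>0}\theta_\mu(x,r),\qquad
\beta_\mu(x,r)^2=\inf_L\frac1{r^{n+2}}\int_{B(x,r)}\dist(y,L)^2\,d\mu(y),$$
where $L$ runs over the affine $n$-planes, and consider the energies
$$\cS(\mu)=\int\!\!\int_0^\infty|\Delta_\mu(x,r)|^2\,\frac{dr}r\,d\mu(x),\qquad
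\cJ(\mu)=\int\!\!\int_0^\infty\beta_\mu(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r\,d\mu(x).$$

\begin{theorem}\label{main1}
For every finite Borel measure $\mu$ in $\R^d$,
\begin{equation}\label{eqmain}
\cS(\mu)\approx\int(\cM\mu)^2\,d\mu+\cJ(\mu),
\end{equation}
with constants depending only on $n$ and $d$.
\end{theorem}

Both sides may be infinite. The finiteness of $\mu$ is necessary, as $\HH^n$ on an $n$-plane shows. For AD-regular measures, uniform rectifiability amounts to a Carleson condition on $\beta_\mu^2$ \cite{DS}, so \eqref{eqmain} is a version for general measures of the theorem in \cite{CGLT}. Our second result is its pointwise form.

\begin{theorem}\label{main2}
Let $\mu$ be a Radon measure in $\R^d$. For $\mu$-a.e.\ $x$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\displaystyle\int_0^1|\Delta_\mu(x,r)|^2\,\frac{dr}r<\infty$.
\item[(b)] $\Theta^*(x,\mu)<\infty$ and $\displaystyle\int_0^1\beta_\mu(x,r)^2\,\theta_\mu(x,r)\,\frac{dr}r<\infty$.
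\end{enumerate}
Moreover, $\lim_{r\to0}\theta_\mu(x,r)$ exists and is finite at $\mu$-a.e.\ point where they hold.
\end{theorem}

Condition (b) is of the kind studied by Azzam and Tolsa \cite{AT}. Notice that Theorem \ref{main2} also covers points of zero density. It gives the following answer to the question in \cite{To3}.

\begin{coro}\label{coro1}
A Radon measure $\mu$ in $\R^d$ is $n$-rectifiable if and only if $\Theta^*(x,\mu)>0$ and \eqref{sq} holds for $\mu$-a.e.\ $x$. In particular, a Borel set $E$ with $\HH^n(E)<\infty$ is $n$-rectifiable if and only if $\mu=\HH^n|_E$ satisfies \eqref{sq} $\mu$-a.e.
\end{coro}

The exponent $2$ cannot be increased in the first statement. Indeed, by \cite{Sh} there is a singular measure $\sigma$ on $\R$ with $|\sigma(I)-\sigma(I')|\le C|I|\,|\log|I||^{-1/2}$ for short adjacent intervals of equal length. The measure $\mu=\sigma\times\HH^{n-1}$ on an $n$-plane then has infinite density a.e., and $|\Delta_\mu(x,r)|\le C|\log r|^{-1/2}$ for small $r$.

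Theorem \ref{main1} also has consequences for singular integrals, through the work of Girela-Sarri\'on \cite{Gi}, of Jaye, Nazarov and Tolsa \cite{JNT}, and of D\c{a}browski and Tolsa \cite{DT}. For the Cauchy transform, the characterization by (a) below is due to Tolsa \cite{To3}.

\begin{coro}\label{coro2}
Let $\mu$ be a Radon measure in $\R^d$ without atoms. The following are equivalent:
\begin{enumerate}
\item[(a)] There is $c$ such that $\cS(\mu|_Q)\le c\,\mu(Q)$ for every cube $Q$.
\item[(b)] There is $c$ such that $\cM\mu\le c$ and $\cJ(\mu|_Q)\le c\,\mu(Q)$ for every cube $Q$.
\item[(c)] For every odd kernel $k$ with $|\nabla^jk(x)|\le c_j|x|^{-n-j}$, $j\ge0$, the associated truncated singular integrals are uniformly bounded in $L^2(\mu)$.
\end{enumerate}
If $n=d-1$, they are also equivalent to the $L^2(\mu)$-boundedness of the Riesz transform. In that case, a compact set is non-removable for Lipschitz harmonic functions if and only if it supports a non-zero measure $\mu$ satisfying \eqref{sq} $\mu$-a.e.
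\end{coro}

The main difficulty is that a square summable sequence of increments need not be summable. A priori, the density could drift slowly to zero and come back. To exclude this we compare the density at two distant scales $r$ and $r/M$. On a ball where $\mu$ is almost flat, the average difference has three main parts: a flux to the neighboring balls, a positive term which measures the tilting of $\mu$, and a negative term which measures the oscillation of its density. The fluxes cancel when we sum over the balls. The other two terms control the flatness of $\mu$ at all the $\log M$ intermediate scales, while the errors involve only the two extreme scales. For large $M$ the errors can therefore be absorbed, and no corona decomposition is needed. The balls which are not flat are handled by Preiss' results on uniform measures in one direction, and by an identity for the heat flow in the other.

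Here is the plan of the paper. Section \ref{sec:prel} introduces a variant of Tolsa's $\alpha$ coefficients and an associated energy $\cA(\mu)$. The comparison of two scales is carried out in Section \ref{sec:flat}. In Sections \ref{sec:SA}--\ref{sec:AS} we show that both sides of \eqref{eqmain} are comparable to $\cA(\mu)$. Theorem \ref{main2} and the corollaries are proved in Section \ref{sec:point}.

We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if also $B\lesssim A$. Unless we indicate otherwise, the constants $c,C$ depend only on $n$ and $d$. We drop the subscript $\mu$ when the measure is clear, and $B_n(z,s)$ denotes a ball in $\R^n$.

\section{Preliminaries}\label{sec:prel}

\subsection{Dyadic cubes}

By the well known one-third trick, there are $2^d$ dyadic lattices of half-open cubes such that every ball $B(x,s)$ lies in a cube $Q$ from one of them with side length $\ell(Q)\in[6s,12s)$. All side lengths are powers of $2$. The next lemma is a standard almost orthogonality estimate.

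\begin{lemma}\label{lemmart}
Let $\mu$ be a finite measure. For each cube $Q$ of a dyadic lattice with $\ell(Q)\le\ell_0$, let $b_Q$ be a function vanishing off $Q$ such that $\int b_Q\,d\mu=0$ and $\Lip(b_Q)\le\eta_Q/\ell(Q)$. If $\sum_Q\eta_Q^2\,\mu(Q)<\infty$, then the sums $s_k=\sum_{\ell(Q)\ge2^{-k}}b_Q$ converge $\mu$-a.e., and
$$\int\sup_k|s_k|^2\,d\mu\lesssim\sum_Q\eta_Q^2\,\mu(Q).$$
\end{lemma}

\begin{proof}
It suffices to prove the inequality when only finitely many generations occur. Convergence then follows by applying it to the tails. Let $b_j$ and $h_j$ be the sums of $b_Q$ and of $\eta_Q\one_Q$ over $\ell(Q)=2^{-j}$, and let $b=\sum_jb_j$. Denote by $\E_k$ the conditional expectation, with respect to $\mu$, on the cubes of side $2^{-k}$. Then $\E_kb_j=0$ for $k\le j$, and $|\E_kb_j-b_j|\lesssim2^{j-k}h_j$ for $k\ge j$. Hence
$$|\E_kb-s_k|+|\E_{k+1}b-\E_kb|\lesssim R_k:=\sum_{j\le k}2^{j-k}h_j.$$
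Since $\sum_k\|R_k\|_{L^2(\mu)}^2\lesssim\sum_Q\eta_Q^2\,\mu(Q)$, we conclude by the orthogonality of martingale differences and Doob's inequality.
\end{proof}

\subsection{The coefficients $\alpha$ and $\delta$}

Fix $\phi(x)=\Phi(|x|^2)$, where $\Phi$ is smooth, $\Phi'<0$ on $[0,1)$, $\Phi=0$ on $[1,\infty)$, and $\int_{\R^n}\phi=1$. Put $\phi_r(x)=r^{-n}\phi(x/r)$ and
$$u(x,r)=u_r(x)=\phi_r*\mu(x).$$
We will often use that
$$\theta(x,r/2)\lesssim u(x,r)\lesssim\theta(x,r),\qquad u(x,s)\le(r/s)^nu(x,r)\quad\text{for }s\le r.$$

Let $\dist_B(\mu,\sigma)$ be the supremum of $|\int\vphi\,d(\mu-\sigma)|$ over the $1$-Lipschitz functions $\vphi$ vanishing off $B$. Given $x\in\supp\mu$ and $r>0$, write $u=u(x,r)$ and consider the quantity
$$\frac{\dist_{B(x,r)}(\mu,u\,\HH^n|_L)}{u\,r^{n+1}}+\biggl(\frac1{u\,r^{n+2}}\int_{B(x,r)}\dist(y,L)^2\,d\mu(y)\biggr)^{1/2}.$$
Let $L(x,r)$ minimize it among the $n$-planes \emph{through $x$}. We choose this plane in a Borel way, and we let $\alpha(x,r)$ be the smaller of $1$ and the minimum value. This is a centered variant of the coefficient introduced in \cite{To1}.

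We denote by $\mang(L,L')$ the norm of the difference of the orthogonal projections onto the directions of $L$ and $L'$. Since all norms on the space of affine maps are equivalent,
\begin{equation}\label{normeq}
\int_{L'}\phi_s(z-y)\dist(z,L)\,d\HH^n(z)\approx\dist(y,L)+s\,\mang(L,L')\qquad\text{for }y\in L'.
\end{equation}

\begin{lemma}\label{lemalpha}
Let $x\in\supp\mu$ and write $u=u(x,r)$, $\alpha=\alpha(x,r)$, $L=L(x,r)$.
\begin{enumerate}
\item[(a)] If $\vphi$ vanishes off $B(x,r/2)$, then
$$\Bigl|\int\vphi\,d\mu-u\int_L\vphi\,d\HH^n\Bigr|\lesssim\alpha\,u\,r^{n+1}\Lip(\vphi).$$
Also $\int_{B(x,r/2)}\dist(y,L)^2d\mu\lesssim\alpha^2u\,r^{n+2}$. In particular,
$$|u(x,r/2)-u|\lesssim\alpha\,u,\qquad\beta(x,r/2)^2\,\theta(x,r/2)\lesssim\alpha^2u^2.$$
\item[(b)] $\mang(L,L(x,r/2))\lesssim\alpha+\alpha(x,r/2)$.
\item[(c)] If $y\in\supp\mu$, $|x-y|\le r/10$, and $\alpha+\alpha(y,r)$ is small enough, then
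$$\Bigl|\frac{u(y,r)}u-1\Bigr|+\frac{\dist(y,L)}r+\mang(L,L(y,r))\lesssim\alpha+\alpha(y,r).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the definition if $\alpha<1$, and it follows from $\mu(B(x,r/2))\lesssim u\,r^n$ if $\alpha=1$. In (b) we may assume that $\alpha$ is small, so that $u(x,r/2)\approx u$. Then we apply (a) at both scales to $\phi_{r/4}(\cdot-x)\dist(\cdot,L)$ and use \eqref{normeq}. The conclusion of (c) is symmetric up to constants, so assume that $u(y,r)\ge u$. Applying (a) at both points to $\phi_{r/4}(\cdot-y)\dist(\cdot,L)$ bounds the last two terms. Applying it then to $\phi_{r/4}(\cdot-y)$ bounds the first one.
\end{proof}

For $x\in\supp\mu$ we also set
$$\delta(x,r)=\min\biggl\{1,\ \frac1{u(x,r)\,r^{n+1}}\int_0^{2r}|\Delta(x,t)|\,t^n\,dt\biggr\}.$$
By Cauchy-Schwarz and Fubini, for $0<R\le\infty$,
\begin{equation}\label{hardy}
\int_0^Ru(x,r)^2\,\delta(x,r)^2\,\frac{dr}r\lesssim\int_0^{2R}|\Delta(x,t)|^2\,\frac{dt}t.
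\end{equation}
Writing $\phi$ as a superposition of indicators of balls, as in \cite{CGLT}, we get
$|u(x,s)-u(x,2s)|\lesssim s^{-n-1}\int_0^s|\Delta(x,t)|\,t^n\,dt$. Therefore
\begin{equation}\label{deltau}
|u(x,2^jr)-u(x,r)|\le C_j\,\delta(x,r)\,u(x,r)
\end{equation}
for all integers $j\le0$, and also for $j=1,2$ if $\delta(x,r)<1$. Neither $\alpha$ nor $\delta$ changes when $\mu$ is multiplied by a constant.

A \emph{weight} is a non-decreasing function $w:(0,\infty)\to(0,\infty)$ with $w(2t)\le8w(t)$. Given a finite measure $\mu$, a weight $w$ and $\ve>0$, we write
\begin{align*}
A(r)&=\int w(u_r)\,\alpha(\cdot,r)^2\,d\mu,&N(r)&=\int_{\{\alpha(\cdot,r)>\ve\}}w(u_r)\,d\mu,\\
D(r)&=\int w(u_r)\,\delta(\cdot,r)^2\,d\mu,&J(r)&=\int\beta(\cdot,r)^2\,\theta(\cdot,r)\,d\mu.
\end{align*}
The weight $w(t)=t^2$ gives the energy
$$\cA(\mu)=\int\!\!\int_0^\infty u(x,r)^2\,\alpha(x,r)^2\,\frac{dr}r\,d\mu(x).$$

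\subsection{Uniform measures}

A non-zero measure is $n$-uniform if $\theta(x,r)$ is constant on $\supp\mu\times(0,\infty)$. It is flat if it is a multiple of $\HH^n$ on an $n$-plane. Let $\UU$ be the class of $n$-uniform measures with $0\in\supp\mu$ and $u(0,1)=1$. This class is weakly compact, and weak convergence in $\UU$ implies local convergence of the supports. Spheres centered on the support of a uniform measure are null. So if Radon measures $\mu_k$ converge weakly to $\mu\in\UU$, and $y_k\in\supp\mu_k$ tend to $y\in\supp\mu$, then
\begin{equation}\label{cont}
\alpha_{\mu_k}(y_k,s)\to\alpha_\mu(y,s)\qquad\text{for every }s>0.
\end{equation}
We need the following results of Preiss \cite{Pr}; for this formulation of the second one see \cite[Section 2.3]{To2}.

\begin{theorem}\label{teopreiss}
Every $\mu\in\UU$ is $n$-rectifiable, and the measures $r^{-n}\mu(r\,\cdot)$ converge weakly to some $\mu_\infty\in\UU$ as $r\to\infty$. There is $\tau_0=\tau_0(n,d)>0$ such that $\mu$ is flat whenever $\supp\mu_\infty\cap B(0,1)$ lies in the $\tau_0$-neighborhood of an $n$-plane.
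\end{theorem}

\subsection{Two Littlewood-Paley estimates}

For a signed measure or function $\nu$ on $\R^n$, let
$$\gamma_\nu(z,s)=s^{-n-1}\sup\Bigl|\int\vphi\,d\nu\Bigr|,$$
where $\vphi$ runs over the $1$-Lipschitz functions vanishing off $B_n(z,s)$ with $\int_{\R^n}\vphi=0$. For a vector valued function $H$ on $\R^n$, let
$$\omega_H(z,s)^2=\inf_{P\text{ affine}}s^{-n-2}\int_{B_n(z,s)}|H-P|^2.$$
The $L^2$ bound for Wilson's intrinsic square function \cite{Wi} and Dorronsoro's theorem \cite{Do} state, respectively, that
\begin{equation}\label{LP}
\int_0^\infty\!\!\int\gamma_g(z,s)^2\,dz\,\frac{ds}s\lesssim\|g\|_2^2,\qquad
\int_0^\infty\!\!\int\omega_H(z,s)^2\,dz\,\frac{ds}s\lesssim\|\nabla H\|_2^2.
\end{equation}

\section{Comparison of the densities at two distant scales}\label{sec:flat}

In this section $\mu$ is finite, $K=1000d$, $M\ge100K$ is a power of $2$, $\rho=1/M$, and $\ve>0$ is small enough depending on $M$. It is essential that \emph{the constants $C$ and the implicit constants do not depend on $M$ or $\ve$}. Constants which may depend on $M$, but not on $\ve$, are denoted by $C_M$.

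\subsection{Flat balls}

Fix $r>0$. Let $\{z_i\}$ be a maximal $r$-separated subset of $\R^d$ and $B_i=B(z_i,r)$. Take smooth functions $\chi_i\ge0$ supported in $4B_i$ such that $\sum_i\chi_i=1$, $\chi_i\gtrsim1$ on $3B_i$, and $|\nabla^k\chi_i|\lesssim r^{-k}$ for $k\le2$.

A point $x\in\supp\mu$ is \emph{good} if $\alpha(x,Kr)\le\ve$, and \emph{bad} otherwise. The index $i$ is \emph{flat} if $5B_i$ contains a good point. In this case we can choose a good point $x_i\in6B_i$ at which $\alpha(\cdot,Kr)^2$ does not exceed its $\mu$-average over $6B_i$. We set
$$a_i=\alpha(x_i,Kr),\quad c_i=u(x_i,Kr),\quad L_i=L(x_i,Kr),\quad B_i^*=B(x_i,100r),$$
$$\Omega_i=\{x\in B_i^*\cap\supp\mu:\dist(x,L_i)\le\ve^{1/2}r\}.$$
By Lemma \ref{lemalpha}, all the good points of $B_i^*$ belong to $\Omega_i$, and
\begin{equation}\label{mass}
\mu(6B_i)\approx\mu(B_i^*)\approx c_ir^n,\qquad u(x,Kr)\gtrsim c_i\quad\text{for }x\in B_i^*.
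\end{equation}

\subsection{Estimates on one flat ball}\label{sub:local}

Fix a flat index $i$, which we mostly omit. After a similarity, and after multiplying $\mu$ by a constant, we have $r=1$, $c_i=1$, $x_i=0$ and $L_i=\R^n$. We refer to this as the \emph{normalization at $i$}. Note that $\supp\chi\subset B(0,10)$. Write $x=(x',x'')\in\R^n\times\R^{d-n}$ and identify $x'$ with $(x',0)$. Let $\nu$ be the image of $\mu|_{B^*}$ under $x\mapsto x'$, and put
$$m=\mu(B^*\setminus\Omega),\qquad f_s=\phi_s*\nu,\qquad e_s(x)=f_s(x')-u_s(x),\qquad\gamma=\gamma_\nu.$$

Lemma \ref{lemalpha}(a) gives $\int_{B^*}|x''|^2d\mu\lesssim a^2$, and so $m\lesssim a^2/\ve\le\ve$. Applying it to $\vphi(x')$ times a cutoff in $x''$, we also get
\begin{equation}\label{proj}
\Bigl|\int\vphi\,d\nu-\int_{\R^n}\vphi\Bigr|\lesssim a\Lip(\vphi)\qquad\text{if }\supp\vphi\subset B_n(0,50).
\end{equation}
Hence, for $|z|\le20$ and $\rho/8\le s\le1$,
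\begin{gather}
\mu(\{y\in\Omega:|y'-z|<s\})\approx\nu(B_n(z,s))\approx s^n,\label{reg}\\
\|f_1-1\|_{C^1(B_n(0,20))}\lesssim a,\qquad\|f_s-1\|_{C^1(B_n(0,20))}\le C_Ma.\label{fs}
\end{gather}
For $|x|\le20$ we have $e_s(x)=\int_{B^*}[\phi_s(x'-y')-\phi_s(x-y)]\,d\mu(y)$. The integrand is non-negative, and
\begin{equation}\label{es}
0\le e_s(x)\lesssim s^{-n-2}\int_{\{y\in B^*:\,|x'-y'|<s\}}|x''-y''|^2\,d\mu(y)\lesssim s^{-n-2}(|x''|^2+a^2).
\end{equation}
In particular,
\begin{equation}\label{us}
\tfrac12\le u_s\le2\ \text{ on }\Omega\cap B(0,20)\ \text{ for }\rho\le s\le1,\qquad\int_{B(0,20)}(u_1-1)^2\,d\mu\lesssim a^2.
\end{equation}

The flux, oscillation and tilting terms described in the introduction are
$$\lambda=\int_{\R^n}\chi\,(f_1-f_\rho),\qquad X=\int_{\R^n}\chi\,(f_\rho-1)^2,\qquad Y=\int\chi\,e_\rho\,d\mu.$$
The error at the top scale will be $a^2$, and the one at the bottom scale will be
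$$\Gamma=\int_{B_n(0,11)}\gamma(\xi,3\rho)^2\,d\xi.$$

\begin{lemma}\label{lemT}
If $\vphi$ is a compactly supported Lipschitz function on $\R^n$, then
$$\Bigl|\int\vphi\,d\nu-\int\vphi f_\rho\Bigr|\lesssim\rho\int\Lip\bigl(\vphi|_{B_n(\xi,2\rho)}\bigr)\,\gamma(\xi,3\rho)\,d\xi.$$
\end{lemma}

\begin{proof}
We have $\vphi-\phi_\rho*\vphi=\int\vphi_\xi\,d\xi$, where
$$\vphi_\xi(y)=\int_{\R^n}\phi_\rho(y-z)\,\phi_\rho\Bigl(\frac{y+z}2-\xi\Bigr)\,(\vphi(y)-\vphi(z))\,dz.$$
This function is supported in $B_n(\xi,2\rho)$, it has zero integral by antisymmetry, and $\Lip(\vphi_\xi)\lesssim\rho^{-n}\Lip(\vphi|_{B_n(\xi,2\rho)})$.
\end{proof}

\begin{lemma}\label{lemdrift}
We have
$$\Bigl|\int\chi\,(u_1-u_\rho)\,d\mu-(\lambda+Y-X)\Bigr|\le\frac12X+C(a^2+\Gamma).$$
\end{lemma}

\begin{proof}
Let $g=f_1-f_\rho$. By \eqref{fs}, $|g|\le1$ on $B_n(0,20)$, and by \eqref{es},
$$\int\chi\,(u_1-u_\rho)\,d\mu=\int\chi(x)\,g(x')\,d\mu(x)+Y+O(a^2).$$
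As $\chi$ is non-negative and has bounded second derivatives, $|\nabla\chi|\lesssim\chi^{1/2}$. Thus $|\chi(x)-\chi(x')|\lesssim|x''|\,\chi(x')^{1/2}+|x''|^2$. By \eqref{proj} and \eqref{fs},
$$\int\chi g^2\,d\nu\le\int_{\R^n}\chi g^2+C_Ma^3\lesssim X+a^2.$$
So Cauchy-Schwarz gives
$$\int\chi(x)\,g(x')\,d\mu(x)=\int\chi g\,d\nu+O(aX^{1/2}+a^2).$$

Next we apply Lemma \ref{lemT} to $\chi g$. Since $\nabla\phi_\rho$ has zero integral, $\rho|\nabla f_\rho|\lesssim\gamma(\xi,3\rho)$ on $B_n(\xi,2\rho)$. Hence, for $|\xi|<11$,
$$\rho\Lip\bigl(\chi g|_{B_n(\xi,2\rho)}\bigr)\lesssim\gamma(\xi,3\rho)+a+\rho\,|f_\rho(\xi)-1|.$$
By Poincar\'e's inequality, and by \eqref{proj} applied to $\phi*\phi_\rho$,
$$\rho\,\|f_\rho-1\|_{L^2(B_n(0,11))}\lesssim\rho\,\|\nabla f_\rho\|_{L^2(B_n(0,11))}+\Bigl|\int_{\R^n}\phi\,(f_\rho-1)\Bigr|\lesssim\Gamma^{1/2}+a.$$
Therefore $\int\chi g\,d\nu=\int\chi gf_\rho+O(a^2+\Gamma)$. Finally,
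$$\int_{\R^n}\chi gf_\rho=\lambda-X+\int_{\R^n}\chi\,(f_1-1)(f_\rho-1)=\lambda-X+O(aX^{1/2}).$$
The lemma follows from these estimates and Young's inequality.
\end{proof}

\begin{lemma}\label{lemcarl}
We have
$$\int_\rho^{1/8}\!\!\int_{\Omega\cap B_i}\alpha(x,s)^2\,d\mu(x)\,\frac{ds}s\lesssim X+Y+\Gamma+C_Mm.$$
\end{lemma}

\begin{proof}
We may assume that $\Omega\cap B_i\ne\varnothing$. Let $V=B_n(z_i',2)$. Then $3B_i$ contains $V$ and all the points $y\in\Omega$ with $\dist(y',V)<\rho$, so that $\chi\gtrsim1$ there. For $\xi\in V$ put
$$H(\xi)=\frac{\int_\Omega\phi_{\rho/4}(\xi-y')\,y''\,d\mu(y)}{\int_\Omega\phi_{\rho/4}(\xi-y')\,d\mu(y)},\qquad
v(\xi)=\rho^{-n-2}\int_{\{y\in\Omega:\,|y'-\xi|<\rho/4\}}|y''-H(\xi)|^2\,d\mu(y).$$
By \eqref{reg} the denominator is comparable to $1$, and differentiation gives $|\nabla H|^2\lesssim v$. If $x,y\in\Omega$ and $|x'-y'|<\rho/2$, then
$$\phi_\rho(x'-y')-\phi_\rho(x-y)\gtrsim\rho^{-n-2}|x''-y''|^2,$$
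because $\Phi'<0$ on $[0,1)$. So Jensen's inequality and Fubini yield
\begin{equation}\label{HY}
\int_V|\nabla H|^2\lesssim\int_Vv\lesssim Y.
\end{equation}
We extend $H$ to $\R^n$ so that $\|\nabla H\|_2^2\lesssim Y$.

Let $\rho\le s\le1/8$ and $z\in V_s:=B_n(z_i',1+s)$, so that $B_n(z,4s)\subset V$. Let $P$ be the affine map which realizes $\omega_H(z,4s)$. Since $|H|\le\ve^{1/2}$ on $V$, we have $|\nabla P|\le1$. Now $P(y')$ is the average of $P$ over $B_n(y',\rho/4)$. Hence, by \eqref{reg},
\begin{equation}\label{W}
\begin{split}
W(z,s)&:=s^{-n-2}\int_{\{y\in\Omega:\,|y'-z|<2s\}}|y''-P(y')|^2\,d\mu(y)\\
&\lesssim\frac{\rho^2}{s^{n+2}}\int_{B_n(z,4s)}v+\omega_H(z,4s)^2.
\end{split}
\end{equation}
Let $g=(f_\rho-1)\one_V$, so that $\|g\|_2^2\lesssim X$. By Lemma \ref{lemT},
\begin{equation}\label{gam}
\gamma(z,2s)^2\lesssim\frac{\rho^2}{s^{n+2}}\int_{B_n(z,4s)}\gamma(\xi,3\rho)^2\,d\xi+\gamma_g(z,2s)^2.
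\end{equation}

Take $x\in\Omega\cap B_i$ with $|x'-z|<s$. Let $L'$ be the graph of $\wt P=P+x''-P(x')$, which is a plane through $x$, and set $b^2=W(z,s)+s^{-2}|x''-P(x')|^2$. Clearly
$$s^{-n-2}\int_{B(x,s)}\dist(y,L')^2\,d\mu(y)\lesssim b^2+C_Mm.$$
If $\vphi$ is $1$-Lipschitz and vanishes off $B(x,s)$, then $\vphi_0(\xi)=\vphi(\xi,\wt P(\xi))$ is $2$-Lipschitz and vanishes off $B_n(z,2s)$. We have
$$\Bigl|\int\vphi\,d\mu-\int\vphi_0\,d\nu\Bigr|\lesssim b\,s^{n+1}+m,\qquad
\Bigl|\int\vphi_0\,d\nu-f_s(z)\int_{\R^n}\vphi_0\Bigr|\lesssim\gamma(z,2s)\,s^{n+1}.$$
For the second estimate we tested $\nu$ with $\vphi_0-(\int\vphi_0)\,\phi_s(\cdot-z)$. Thus for some constant $c'$,
$$s^{-n-1}\dist_{B(x,s)}(\mu,c'\HH^n|_{L'})\lesssim b+\gamma(z,2s)+C_Mm.$$
Testing with $\phi_s(\cdot-x)$ shows that $c'$ may be replaced by $u(x,s)$. In view of \eqref{us}, it follows that $\alpha(x,s)^2\lesssim b^2+\gamma(z,2s)^2+C_Mm$. We average over $z\in B_n(x',s)$ and integrate in $x$. By \eqref{reg} we obtain
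$$\int_{\Omega\cap B_i}\alpha(x,s)^2\,d\mu(x)\lesssim\int_{V_s}\bigl(W(z,s)+\gamma(z,2s)^2\bigr)\,dz+C_Mm.$$
It remains to integrate in $s$ and to use \eqref{HY}, \eqref{W}, \eqref{gam} and \eqref{LP}.
\end{proof}

\begin{lemma}\label{lemerr}
Let $\Omega'=\Omega\cap B(0,12)$. Then:
\begin{enumerate}
\item[(a)] $\Gamma\lesssim\int_{\Omega'}\alpha(x,K\rho)^2\,d\mu(x)+C_Mm$.
\item[(b)] $X+\int_{\Omega'}(u_\rho-1)^2\,d\mu\lesssim a^2+m+C_M\int_{\Omega'}\delta(x,1)^2\,d\mu(x)$.
\item[(c)] $Y\lesssim a^2+C_M\,\beta(0,100)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $|\xi|<11$, let $x\in\Omega$ with $|x'-\xi|<\rho$, and write $L'=L(x,K\rho)$. Take $\vphi$ as in the definition of $\gamma(\xi,3\rho)$. Let $\wt\vphi(y)=\vphi(y')\,\zeta(|y''-x''|/\rho)$, where $\zeta$ is a cutoff equal to $1$ on $[0,4]$ and to $0$ on $[5,\infty)$. By Lemma \ref{lemalpha}(a) and \eqref{us},
$$\Bigl|\int\vphi\,d\nu\Bigr|\lesssim m+\alpha(x,K\rho)\,\rho^{n+1}+\Bigl|\int_{L'}\wt\vphi\,d\HH^n\Bigr|.$$
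The last integral vanishes if $L'$ is a graph over $\R^n$ with slope at most $1$, and it is always $O(\rho^{n+1})$. On the other hand, testing with $\phi_\rho(y-x)|y''|$ and using \eqref{normeq}, we find that $\mang(L',\R^n)\lesssim\alpha(x,K\rho)+C_Ma$. So $\alpha(x,K\rho)\gtrsim1$ if $L'$ is not such a graph. In both cases $\gamma(\xi,3\rho)\lesssim\alpha(x,K\rho)+C_Mm$. Now square, average in $x$ using \eqref{reg}, and integrate in $\xi$.

(b) The bound for the integral follows from \eqref{deltau} and \eqref{us}. By \eqref{proj} and \eqref{fs},
$$X\le\int\chi\,(f_\rho-1)^2\,d\nu+C_Ma^3\lesssim m+\int_{\Omega'}\bigl[(u_\rho-1)^2+e_\rho^2\bigr]\,d\mu+a^2.$$
By \eqref{es}, $\int_{\Omega'}e_\rho^2\,d\mu\le C_M\ve a^2\le a^2$.

(c) Let $L'$ realize $\beta(0,100)$, which is $O(a)$. Testing with $\phi\,\dist(\cdot,L')$, we see that $L'$ is the graph of an affine map with slope $O(a)$. Thus
$$|x''-y''|\lesssim\dist(x,L')+\dist(y,L')+a\,|x'-y'|.$$
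Insert this in the first bound of \eqref{es} and use \eqref{reg}.
\end{proof}

\subsection{Cancellation of the fluxes}

We return to the original measure. The symbols $m_i,\lambda_i,X_i,Y_i,\Gamma_i$ denote the above quantities, computed in the normalization at $i$. Given a weight $w$, we write
$$\langle q\rangle=\sum_{i\text{ flat}}w(c_i)\,c_i\,r^n\,q_i.$$
The balls $B_i^*$ have bounded overlap. So by \eqref{mass} and the choice of $x_i$,
\begin{equation}\label{am}
\langle a^2\rangle\lesssim A(Kr),\qquad\langle m\rangle\lesssim N(Kr).
\end{equation}

\begin{lemma}\label{lemflux}
Let $G$ satisfy $t|G'(t)|+t^2|G''(t)|\le C_G\,w(t)$. There are numbers $F_{ij}$, defined for all flat $i$ and all $j$, which vanish if $|z_i-z_j|>9r$ and satisfy
$$\sum_jF_{ij}=c_i^2\,G'(c_i)\,r^n\lambda_i,\qquad|F_{ij}|\lesssim C_G\,w(c_i)\,c_i\,r^na_i,$$
$$\sum_{i,j\ \mathrm{flat}}|F_{ij}+F_{ji}|+\sum_{i\ \mathrm{flat},\ j\ \mathrm{not\ flat}}|F_{ij}|\lesssim C_G\bigl(A(Kr)+N(Kr)\bigr).$$
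\end{lemma}

\begin{proof}
Let $\psi=\phi_r-\phi_{r/M}$. For an $n$-plane $L$ define
$$T_{ij}^L(x)=\int_L\psi(p-q)\,\bigl[\chi_j(p)\chi_i(q)-\chi_i(p)\chi_j(q)\bigr]\,d\HH^n(q),$$
where $p$ is the orthogonal projection of $x$ on $L$. Then $T_{ij}^L=-T_{ji}^L$ and $\int_LT_{ij}^L\,d\HH^n=0$. Further, $T_{ij}^L\equiv0$ unless $|z_i-z_j|\le9r$ and $L$ meets both $4B_i$ and $4B_j$. Set
$$\lambda_{ij}=\frac1{c_ir^n}\int_{B_i^*}T_{ij}^{L_i}\,d\mu,\qquad F_{ij}=c_i^2\,G'(c_i)\,r^n\lambda_{ij}.$$

Work in the normalization at $i$. Since $\int_{\R^n}\psi=0$, on $\R^n$ we have $\sum_jT_{ij}^{L_i}=\psi*\chi_i$, the convolution being taken in $\R^n$. Thus $\sum_j\lambda_{ij}=\lambda_i$. In the definition of $T_{ij}^L$ substitute $q=p+O_L\xi$, where $O_L$ is an isometry from $\R^n$ onto the direction of $L$. Then derivatives fall only on $\chi_i$ and $\chi_j$, while $\int_{\R^n}|\psi|\le2$. Hence $\|T_{ij}^L\|_{C^1}\lesssim1$, and $|\lambda_{ij}|\lesssim a_i$ by \eqref{proj}.

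Suppose that $j$ is flat and $|z_i-z_j|\le9$. Then $|x_j|\le21$, and Lemma \ref{lemalpha}(c) applies to $x_i$ and $x_j$. The same substitution gives
$$\|T_{ij}^{L_i}-T_{ij}^{L_j}\|_{C^1(B(0,50))}\lesssim a_i+a_j.$$
Let $\zeta$ be a cutoff equal to $1$ on $B(0,40)$ and supported in $B(0,50)\subset B_i^*\cap B_j^*$. For $L=L_i$ or $L_j$, the points where $\zeta\ne1$ and $T_{ij}^L\ne0$ are at distance at least $1$ from $L$. So, by Chebyshev's inequality,
$$\int_{B_i^*}T_{ij}^{L_i}\,d\mu+\int_{B_j^*}T_{ji}^{L_j}\,d\mu=\int\zeta\,\bigl(T_{ij}^{L_i}-T_{ij}^{L_j}\bigr)\,d\mu+O(a_i^2+a_j^2).$$
Both $\zeta T_{ij}^{L_i}$ and $\zeta T_{ij}^{L_j}$ have zero integral over $L_i$. For the second function this is because the projection from $L_i$ to $L_j$ has constant Jacobian. By Lemma \ref{lemalpha}(a), the last integral is therefore $O(a_i(a_i+a_j))$. In the original scale we have shown that
$$|c_i\lambda_{ij}+c_j\lambda_{ji}|\lesssim c_i(a_i^2+a_j^2).$$
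Also, $|c_iG'(c_i)-c_jG'(c_j)|\lesssim C_G\,w(c_i)(a_i+a_j)$ by Lemma \ref{lemalpha}(c). Consequently
$$|F_{ij}+F_{ji}|\lesssim C_G\,w(c_i)\,c_i\,r^n(a_i^2+a_j^2).$$
Since $c_i\approx c_j$, the first sum is bounded by means of \eqref{am}.

If $j$ is not flat and $F_{ij}\ne0$, then $L_i$ meets $4B_j$, and so $\mu(5B_j)\gtrsim c_ir^n$. By \eqref{mass}, $|F_{ij}|\lesssim C_G\int_{5B_j}w(u_{Kr})\,d\mu$. As $5B_j$ contains no good points, this bounds the second sum.
\end{proof}

\subsection{Summing over the balls and the scales}

\begin{propo}\label{propmain}
Let $G(t)=\frac12\log(1+t^2)$ or $G(t)=\frac12t^2$. Put $w(t)=tG'(t)$ and $E(r)=\int G(u_r)\,d\mu$. One can choose $M$ and $\ve$, depending only on $n$ and $d$, so that for all $r_0>0$,
\begin{equation}\label{fw}
\int_{r_0/8}^\infty A\,\frac{dr}r+\int_{r_0/M}^{r_0}E\,\frac{dr}r\lesssim\int_{r_0/M}^{r_0/8}A\,\frac{dr}r+\int_0^\infty(N+D)\,\frac{dr}r.
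\end{equation}
If $G(t)=\frac12t^2$, then also
\begin{equation}\label{bw}
\int_{r_0/8}^\infty A\,\frac{dr}r\lesssim\int_{r_0/M}^{r_0}(A+E)\,\frac{dr}r+\int_0^\infty(N+J)\,\frac{dr}r.
\end{equation}
\end{propo}

\begin{proof}
We leave $M$ free for the moment. Fix $r$ and write
$$\cE=A(Kr)+A(Kr/M)+C_MN(Kr).$$
By \eqref{am}, \eqref{us} and Lemma \ref{lemerr}(a), $\langle a^2+\Gamma+C_Mm\rangle\lesssim\cE$. Every good point lies in $\Omega_i\cap B_i$ for some flat $i$. At the bad points we use that $w(u_s)\le C_Mw(u_{Kr})$ for $r/M\le s\le r$. So by Lemma \ref{lemcarl} there is $C_1>0$, independent of $M$, such that
\begin{equation}\label{sumcarl}
\int_{r/M}^{r/8}A(s)\,\frac{ds}s\le C_1\langle X+Y\rangle+C\cE.
\end{equation}

Consider the sum
$$\Lambda=\sum_{i\text{ flat}}G'(c_i)\int_{\Omega_i}\chi_i\,(u_r-u_{r/M})\,d\mu.$$
Replacing each $\Omega_i$ by $\R^d$ changes it by at most $C_M\langle m\rangle$. Lemma \ref{lemflux} gives $|\langle\lambda\rangle|\lesssim\cE$. Hence, by Lemma \ref{lemdrift},
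\begin{equation}\label{Lambda}
|\Lambda-\langle Y\rangle+\langle X\rangle|\le\tfrac12\langle X\rangle+C\cE.
\end{equation}

Now write $E(r)-E(r/M)=\sum_i\int\chi_i\,[G(u_r)-G(u_{r/M})]\,d\mu$. On $\Omega_i\cap\supp\chi_i$, Taylor's formula and \eqref{us} give
$$G(u_r)-G(u_{r/M})\ge G'(c_i)(u_r-u_{r/M})-Cw(c_i)\Bigl[\Bigl(\frac{u_r}{c_i}-1\Bigr)^2+\Bigl(\frac{u_{r/M}}{c_i}-1\Bigr)^2\Bigr].$$
The rest of the sum involves only bad points. There we use that $u_{r/M}\le M^nu_r$, which implies $G(u_r)-G(u_{r/M})\ge-C_Mw(u_{Kr})$. By \eqref{us} and Lemma \ref{lemerr}(b) we obtain
$$\Lambda\le E(r)-E(r/M)+C\cE+C_MD(r),\qquad\langle X\rangle\le C\cE+C_MD(r).$$
Together with \eqref{sumcarl} and \eqref{Lambda}, this yields
\begin{equation}\label{fw0}
\int_{r/M}^{r/8}A(s)\,\frac{ds}s\le C_1\bigl(E(r)-E(r/M)\bigr)+C\cE+C_MD(r).
\end{equation}

If $G(t)=\frac12t^2$, then
$$G(u_{r/M})-G(u_r)\ge c_i(u_{r/M}-u_r)-\tfrac12(u_r-c_i)^2,$$
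and at the bad points the left side is at least $-Cw(u_{Kr})$. Thus $-\Lambda\le E(r/M)-E(r)+C\cE$. Moreover, $\langle Y\rangle\le C\cE+C_MJ(Kr)$ by Lemma \ref{lemerr}(c) and \eqref{mass}. So \eqref{sumcarl} and \eqref{Lambda} also yield
\begin{equation}\label{bw0}
\int_{r/M}^{r/8}A(s)\,\frac{ds}s\le2C_1\bigl(E(r/M)-E(r)\bigr)+C\cE+C_MJ(Kr).
\end{equation}

Integrate \eqref{fw0} and \eqref{bw0} over $r>r_0$ with respect to $dr/r$. This is legitimate because $A(r)+E(r)\lesssim\|\mu\|^3r^{-2n}$. The integral of $E(r/M)-E(r)$ equals $\int_{r_0/M}^{r_0}E\,\frac{dr}r$. The left sides give at least $\log(M/8)\int_{r_0/8}^\infty A\,\frac{dr}r$. The terms with $A$ on the right give at most $C_2\int_{r_0/M}^\infty A\,\frac{dr}r$, with $C_2$ independent of $M$. We choose $M$ with $\log(M/8)\ge C_2+1$, and then $\ve$.
\end{proof}

\section{The square function controls the $\alpha$ coefficients}\label{sec:SA}

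In this section we take $w(t)=t^2/(1+t^2)$. In view of \eqref{fw}, our task is to estimate $N$ in terms of $D$. The compactness argument follows the pattern of \cite{CGLT} and \cite{To3}, and the propagation of flatness in the next lemma comes from \cite{PTT} and \cite{To2}.

\begin{lemma}\label{lemunif}
There is $\ve_1>0$ with the following property. For all $\ve,\eta>0$ there is $\sigma=2^{-k}<1$ such that, for every $\mu\in\UU$, the set
$$Z_\mu=\{y\in\supp\mu:\ |y|\le1/4,\ \alpha(y,\sigma)\ge\ve\}$$
satisfies $\mu(Z_\mu)\le\eta$, and it is empty if $\alpha(0,1)\le\ve_1$.
\end{lemma}

\begin{proof}
If $\mu\in\UU$ and $\alpha(0,2^j)\le\tau_1<1$ for all $j\ge1$, then $\alpha_{\mu_\infty}(0,2)\le\tau_1$. Hence $\supp\mu_\infty\cap B(0,1)$ lies within $C\tau_1^{2/(n+2)}$ of a plane. We fix $\tau_1$ so small that, by Theorem \ref{teopreiss}, this forces $\mu$ to be flat. By compactness and \eqref{cont}, for every $\ve>0$ there is then an integer $p(\ve)$ such that, for $\mu\in\UU$ and $y\in\supp\mu$,
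$$\alpha(y,2^js)\le\tau_1\ \text{ for }1\le j\le p(\ve)\quad\Longrightarrow\quad\alpha(y,s)<\ve.$$
Let $p=p(\tau_1)$. By induction, if $\alpha(y,\cdot)\le\tau_1$ at $p$ consecutive dyadic scales, the same holds at all the smaller ones. Therefore
\begin{equation}\label{propag}
\alpha(y,2^{-j}s)\le\tau_1\ \text{ for }0\le j<p\quad\Longrightarrow\quad\alpha(y,2^{-j}s)<\ve\ \text{ for all }j\ge p(\ve).
\end{equation}

A measure with $\alpha(0,1)=0$ is flat in $B(0,1)$. So, by compactness again, there is $\ve_1>0$ such that $\alpha(0,1)\le\ve_1$ implies the hypothesis of \eqref{propag} for $s=1/4$ and all $y\in\supp\mu$ with $|y|\le1/4$. This gives the second assertion for all large $k$.

Suppose that the first one fails for infinitely many $k$, for some measures $\mu_k\in\UU$ and the corresponding sets $Z_k$. Along a subsequence, $\mu_k\to\mu\in\UU$ and $\mu_k|_{Z_k}\to\mu'$ weakly, with $0\ne\mu'\le\mu$. Since $\mu$ is rectifiable, $\alpha_\mu(y,s)\to0$ as $s\to0$ for $\mu$-a.e.\ $y$, and so for some $y\in\supp\mu'$. Take $y_k\in Z_k$ tending to $y$. By \eqref{cont}, there is a dyadic $s$ such that $\mu_k$ and $y_k$ satisfy the hypothesis of \eqref{propag} for all large $k$. Then $y_k\notin Z_k$ for large $k$, which is a contradiction.
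\end{proof}

For $x\in\supp\mu$ put
$$\bar\delta(x,r)^2=\delta(x,r)^2+\frac1{u(x,r)\,r^n}\int_{B(x,r/4)}\delta(y,r)^2\,d\mu(y).$$
We say that $(x,r)$ is \emph{$l$-regular} if $\bar\delta(x,2^jr)\le1/l$ for $0\le j\le l$.

\begin{lemma}\label{lemtransfer}
Let $0<\ve\le\ve_1$ and $\eta>0$, and let $\sigma$ be as in Lemma \ref{lemunif}. If $l$ is large enough, depending on $\ve$ and $\eta$, then for every Radon measure $\mu$ and every $l$-regular pair $(x,r)$, the set
$$Z(x,r)=\{y\in B(x,r/4):\ (y,r)\text{ is $l$-regular},\ \alpha(y,\sigma r)>\ve\}$$
has measure at most $2\eta\,u(x,r)\,r^n$, and it is empty if $\alpha(x,r)\le\ve$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\mu_l$, with $l\to\infty$, normalized so that $x=0$, $r=1$ and $u_{\mu_l}(0,1)=1$. Call $Z_l$ the corresponding sets. By \eqref{deltau}, $u_{\mu_l}(0,2^j)\to1$ for each $j\in\Z$. So a subsequence converges weakly to a measure $\mu$ with $0\in\supp\mu$ and $u_\mu(0,1)=1$.

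Let $y\in\supp\mu$ and $R=2^j>4|y|$, $j\ge0$. Since $\bar\delta_{\mu_l}(0,R)\to0$, there are $y_l\in\supp\mu_l$ tending to $y$ with $\delta_{\mu_l}(y_l,R)\to0$. By Fatou's lemma, $\Delta_\mu(y,t)=0$ for a.e.\ $t<2R$. As $R$ is arbitrarily large and $\Delta_\mu(y,\cdot)$ is left continuous, this holds for all $t>0$. Thus, for $y,z\in\supp\mu$, $t<t'$ and $k$ large,
$$\mu(B(y,t))=2^{-kn}\mu(B(y,2^kt))\le2^{-kn}\mu(B(z,2^kt'))=\mu(B(z,t')).$$
It follows that $\theta_\mu(y,t)$ does not depend on $y\in\supp\mu$. It is periodic in $\log t$, and hence bounded above and below. By the theorem of \cite{TT} quoted in the introduction, $\mu$ is rectifiable. So this periodic function has a limit as $t\to0$, and it is constant. That is, $\mu\in\UU$.

Suppose that $y_l\in Z_l$ tend to $y$ along a subsequence. Then $u_\mu(y,1)>0$, and \eqref{deltau} gives $u_\mu(y,2^{-j})=u_\mu(y,1)$ for all $j\ge0$. So $y\in\supp\mu$, and $y\in Z_\mu$ by \eqref{cont}. Since $Z_\mu$ is compact, $\limsup\mu_l(Z_l)\le\mu(Z_\mu)\le\eta$. If $\alpha_{\mu_l}(0,1)\le\ve$ for infinitely many $l$, then $Z_\mu$ is empty, and so is $Z_l$ for large $l$. This contradicts the choice of $\mu_l$.
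\end{proof}

\begin{lemma}\label{lemND}
For every finite measure and every $\ve>0$,
$$\int_0^\infty N(r)\,\frac{dr}r\le C(\ve)\int_0^\infty D(r)\,\frac{dr}r.$$
\end{lemma}

\begin{proof}
We may assume that $\ve\le\ve_1$. By \eqref{deltau}, there is $c>0$ such that
\begin{equation}\label{doub}
\delta(x,r)\le c\ \Longrightarrow\ u(y,r)\approx u(x,r)\approx\theta(x,r/8)\quad\text{for all }y\in B(x,r/4).
\end{equation}
Using Fubini on $\{\delta(\cdot,r)\le c\}$, and the bound $\bar\delta\lesssim1$ on its complement, we deduce that $\int w(u_r)\,\bar\delta(\cdot,r)^2\,d\mu\lesssim D(r)$. Let $\eta$ be small and take $\sigma$ and $l$ as above. Let $I(r)$ be the integral of $w(u_r)$ over the points $x$ such that $(x,r)$ is not $l$-regular. Then
$$I(r)\le C(l)\sum_{j=0}^lD(2^jr).$$

Fix $r$. Let $Z$ be the set of those $y$ such that $(y,r)$ is $l$-regular and $\alpha(y,\sigma r)>\ve$, and let $\{y_k\}$ be a maximal $r/4$-separated subset of $Z$. If $l$ is large, then $u_{\sigma r}\le2u_r$ on $Z$ by \eqref{deltau}. So by \eqref{doub} and Lemma \ref{lemtransfer},
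$$\int_Zw(u_{\sigma r})\,d\mu\lesssim\eta\sum_kw(u(y_k,r))\,u(y_k,r)\,r^n\lesssim\eta\sum_k\int_{B(y_k,r/8)}w(u_r)\,d\mu.$$
The last balls are disjoint. If $x\in B(y_k,r/8)$ and $(x,r)$ is $l$-regular, then $y_k\in Z(x,r)$, and hence $\alpha(x,r)>\ve$. We conclude that
$$N(\sigma r)\le C\eta\,N(r)+C(\sigma)\,I(r).$$
Choose $\eta$ so that $C\eta\le1/2$ and integrate over $r>r_0$. The term with $N(r)$ has finite integral and can be absorbed. Then let $r_0\to0$.
\end{proof}

\begin{propo}\label{propSA}
Let $\mu$ be finite and $w(t)=t^2/(1+t^2)$. Then
$$\int_0^\infty A(r)\,\frac{dr}r\lesssim\int_0^\infty D(r)\,\frac{dr}r,$$
and if the right side is finite, then $\Theta_*(x,\mu)<\infty$ $\mu$-a.e. Moreover, $\cA(\mu)\lesssim\cS(\mu)$.
\end{propo}

\begin{proof}
Assume that the right side is finite. Since $A\le\|\mu\|$, \eqref{fw} and Lemma \ref{lemND} show that the left side is finite too. Then the first term on the right of \eqref{fw} tends to $0$ with $r_0$, and the inequality follows. From \eqref{fw} we also get $\liminf_{r\to0}\int\log(1+u_r^2)\,d\mu<\infty$, and so $\Theta_*<\infty$ a.e.\ by Fatou's lemma.

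Finally, apply the inequality to $\mu/t$ and use \eqref{hardy}. This gives
$$\int\!\!\int_0^\infty\frac{u^2\alpha^2}{1+u^2/t^2}\,\frac{dr}r\,d\mu\lesssim\cS(\mu),$$
and we let $t\to\infty$.
\end{proof}

\section{The $\alpha$ coefficients control the densities}\label{sec:AM}

\begin{propo}\label{propAM}
Let $\mu$ be finite and $w(t)=\min(t,1)^3$. Suppose that $\cA_0:=\int_0^\infty A(r)\frac{dr}r<\infty$. Then $\lim_{r\to0}\theta(x,r)$ exists in $[0,\infty]$ for $\mu$-a.e.\ $x$. Moreover, for some $C_3=C_3(n,d)$,
$$\mu(\{\cM\mu>C_3\})\lesssim\cA_0.$$
\end{propo}

\begin{proof}
Fix $M$ and $\ve$ as in Section \ref{sec:flat}, depending only on $n$ and $d$. Constants may now depend on them, so that $N\lesssim A$ and $m_i\lesssim a_i^2$. Let $G$ be a smooth non-decreasing function which equals $0$ near $0$ and $1$ near $\infty$. Then $G+tG'+t^2|G''|\le C_Gw$, and we let constants depend on $C_G$ as well. We claim that for each $r>0$,
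\begin{equation}\label{decomp}
G(u_r)-G(u_{r/M})=\sum_{i\text{ flat}}b_i+e\quad\text{on }\supp\mu,\qquad\|e\|_{L^1(\mu)}\lesssim A(Kr),
\end{equation}
where $b_i$ vanishes off $B(x_i,30r)$, $\int b_i\,d\mu=0$, and $\Lip(b_i)\lesssim w(c_i)\,a_i/r$.

For flat $i$, let $h_i$ be $c_iG'(c_i)$ times the function which in the normalization at $i$ reads $\chi(x)\,(f_1-f_\rho)(x')$. By \eqref{fs}, $\Lip(h_i)\lesssim w(c_i)\,a_i/r$. So Lemma \ref{lemalpha}(a) and Lemma \ref{lemflux} give
$$\int h_i\,d\mu=\sum_jF_{ij}+O\bigl(w(c_i)\,c_i\,r^na_i^2\bigr).$$
Using Taylor's formula, \eqref{fs} and \eqref{es} on $\Omega_i$, and the bound $m_i\lesssim a_i^2$ off $\Omega_i$, we also get
$$\int\bigl|\chi_i\,[G(u_r)-G(u_{r/M})]-h_i\bigr|\,d\mu\lesssim w(c_i)\,c_i\,r^na_i^2.$$
The indices which are not flat contribute $O(N(Kr))$ in $L^1(\mu)$. Put $\zeta_i=\phi_r(\cdot-x_i)/u(x_i,r)$, so that $\int\zeta_i\,d\mu=1$, and define
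$$b_i=h_i-\Bigl(\int h_i\,d\mu\Bigr)\zeta_i+\frac12\sum_{j\text{ flat}}F_{ij}\,(\zeta_i-\zeta_j).$$
These functions have the required properties, and
$$\sum_{i\text{ flat}}(h_i-b_i)=\sum_{i\text{ flat}}\zeta_i\Bigl[\int h_i\,d\mu-\sum_{j\text{ flat}}F_{ij}+\frac12\sum_{j\text{ flat}}(F_{ij}+F_{ji})\Bigr].$$
By Lemma \ref{lemflux} and \eqref{am}, the $L^1(\mu)$ norm of this sum is $O(A(Kr))$. This proves \eqref{decomp}.

Choose $t\in[1,M]$ so that the radii $r_k=tM^{-k}$ satisfy $\sum_{k\in\Z}A(Kr_k)\lesssim\cA_0$. As $\mu$ is finite, there is $k_0$ such that $G(u_{r_k})\equiv0$ for $k\le k_0$. We add the identities \eqref{decomp} for $r=r_k$, $k\ge k_0$. To each $b_i$ we assign a cube $Q\supset B(x_i,30r_k)$, from one of the $2^d$ lattices, with $\ell(Q)\in[180r_k,360r_k)$. Each cube is used a bounded number of times. Also $Q\subset B(x_i,Kr_k/2)$, and so $\mu(Q)\lesssim c_ir_k^n$. Since $w\le1$, \eqref{am} shows that Lemma \ref{lemmart} applies in each lattice, with $\sum\eta_Q^2\,\mu(Q)\lesssim\cA_0$. The sum of the $L^1(\mu)$ norms of the errors is $O(\cA_0)$ too. Hence $G(u_{r_k})$ converges $\mu$-a.e.\ as $k\to\infty$, and by Chebyshev's inequality
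$$\mu\bigl(\{\sup_kG(u_{r_k})\ge1\}\bigr)\lesssim\cA_0.$$
Since $\cM\mu\lesssim\sup_ku_{r_k}$, one fixed choice of $G$ gives the estimate for $\cM\mu$.

Now let $G$ run over a countable family containing, for all rationals $0<p<q$, a function equal to $0$ on $[0,p]$ and to $1$ on $[q,\infty)$. We find that $u(x,r_k)$ has a limit $\ell(x)\in[0,\infty]$ for a.e.\ $x$. If $\ell(x)$ is $0$ or $\infty$, then $\theta(x,r)$ has the same limit. At almost every other point, $u(x,r)$ is bounded below for $r\le1$, and so $\int_0^1\alpha(x,r)^2\frac{dr}r<\infty$. Then we can choose $s=s(r)\in[4r,8r]$ so that $\alpha(x,s)\to0$ as $r\to0$. If $r_k\in(r/M,r]$, Lemma \ref{lemalpha}(a) gives
$$\frac{u(x,r_k)}{u(x,s)}\to1,\qquad\frac{\theta(x,r)}{u(x,s)}\to\HH^n(B_n(0,1)).$$
Thus $\theta(x,r)$ converges.
\end{proof}

\begin{coro}\label{coroAM}
For every finite measure, $\int(\cM\mu)^2\,d\mu+\cJ(\mu)\lesssim\cA(\mu)$.
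\end{coro}

\begin{proof}
The estimate for $\cJ$ is contained in Lemma \ref{lemalpha}(a). Applied to $\mu/t$, Proposition \ref{propAM} gives
$$\mu(\{\cM\mu>C_3t\})\lesssim\int\!\!\int_0^\infty\min(u/t,1)^3\,\alpha^2\,\frac{dr}r\,d\mu.$$
Integrate with respect to $t\,dt$, and note that $\int_0^\infty\min(u/t,1)^3\,t\,dt=\frac32u^2$.
\end{proof}

\section{The $\beta$ coefficients and the densities control the $\alpha$ coefficients}\label{sec:JA}

In this section $\mu\ne0$ is finite, $w(t)=t^2$, and we abbreviate
$$\cJ^*=\int(\cM\mu)^2\,d\mu+\cJ(\mu).$$
To apply \eqref{bw} we have to estimate $N$ in terms of $\cJ^*$. We do this by differentiating twice the integral of the cube of the heat extension of $\mu$. Computations of this type are familiar for the entropy; see \cite{Vi} and \cite{Ni}.

\subsection{An identity for the heat flow}

Put $\kappa=d-n$ and
$$P(z,t)=(2\pi t)^{-d/2}\int e^{-|z-y|^2/2t}\,d\mu(y),\qquad U=t^{\kappa/2}P,\qquad W=\log P.$$
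Let $\pi_{z,t}$ be the probability measure proportional to $e^{-|z-y|^2/2t}\,d\mu(y)$. Let $v$ and $\Sigma$ be the mean and the covariance matrix of $(y-z)/\sqrt t$ under $\pi_{z,t}$. Then
\begin{equation}\label{cumul}
\sqrt t\,\nabla W=v,\qquad t\,\nabla^2W=\Sigma-\mathrm{Id}.
\end{equation}
Denote by $\sigma_1\ge\dots\ge\sigma_d\ge0$ the eigenvalues of $\Sigma$, and set
$$T=\tr\Sigma-n,\qquad\tau=\sum_{i>n}\sigma_i,\qquad q=\sum_{i\le n}(1-\sigma_i)^2+v\cdot\Sigma v+\tau.$$
For a function $g(z,t)$ we write
$$[g]=t^\kappa\int g\,P^3\,dz=t^{-\kappa/2}\int g\,U^3\,dz,\qquad\cI(t)=[1].$$

\begin{lemma}\label{lemheat}
With $|\cdot|$ the Hilbert-Schmidt norm,
$$t\,(t\cI'-2\cI)'=\bigl[\,2(|\Sigma-\mathrm{Id}|^2-\kappa)+T^2+3\,v\cdot\Sigma v\,\bigr]\ge[q]-5[\tau].$$
Moreover, $\cI+t|\cI'|\lesssim\int(\cM\mu)^2\,d\mu$.
\end{lemma}

\begin{proof}
Every integrand below is $P^3$ times a polynomial in the moments of $y-z$ under $\pi_{z,t}$. Such functions are integrable, by Jensen's inequality and the boundedness of $P$, and this justifies the integrations by parts. Let $I=\int P^3\,dz$, and denote the Laplacian by $\triangle$. Let $I_1,\dots,I_5$ be the integrals against $P^3dz$ of
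$$|\nabla^2W|^2,\quad(\triangle W)^2,\quad\nabla W\cdot\nabla^2W\,\nabla W,\quad|\nabla W|^2\triangle W,\quad|\nabla W|^4.$$
Since $\partial_tW=\frac12(\triangle W+|\nabla W|^2)$, we have
$$I'=\int P^3\triangle W=-3\int P^3|\nabla W|^2.$$
Differentiating the last expression and integrating by parts, we get
$$I''=3I_2+\tfrac{15}2I_4+\tfrac92I_5.$$
The divergences of $P^3|\nabla W|^2\nabla W$ and of $P^3(\nabla^2W\,\nabla W-\triangle W\,\nabla W)$ have zero integral. That is,
$$3I_5+2I_3+I_4=0,\qquad I_1+3I_3=I_2+3I_4.$$
Hence $I''=2I_1+I_2+3I_3$. By \eqref{cumul}, these formulas read
\begin{align*}
t^{\kappa+1}I'&=[T-\kappa]=-3[\,|v|^2],\\
t^{\kappa+2}I''&=\bigl[\,2|\Sigma-\mathrm{Id}|^2+(T-\kappa)^2+3\,v\cdot\Sigma v+T-\kappa\,\bigr].
\end{align*}
As $\cI=t^\kappa I$, it follows that $t\cI'=[T]$ and
$$t^2\cI''=\bigl[\,2(|\Sigma-\mathrm{Id}|^2-\kappa)+T^2+T+3\,v\cdot\Sigma v\,\bigr].$$
Subtracting gives the identity. The inequality holds because $|\Sigma-\mathrm{Id}|^2-\kappa\ge\sum_{i\le n}(1-\sigma_i)^2-2\tau$.

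Integrating first in $z$, we find
$$\cI(t)=Ct^{-n}\iiint e^{-(|x-y|^2+|x-y_1|^2+|y-y_1|^2)/6t}\,d\mu(x)\,d\mu(y)\,d\mu(y_1).$$
So $\cI+t|\cI'|\lesssim\int\bigl(t^{-n/2}\int e^{-|x-y|^2/12t}\,d\mu(y)\bigr)^2d\mu(x)\lesssim\int(\cM\mu)^2\,d\mu$.
\end{proof}

By Fubini, for every $R>0$,
\begin{equation}\label{amb}
R^{-\kappa}\int_{\R^d}\theta(z,R)^2\,\beta(z,R)^2\,dz\lesssim J(2R).
\end{equation}

\begin{lemma}\label{lemq}
We have $\int_0^\infty[q]\,\frac{dt}t\lesssim\cJ^*$.
\end{lemma}

\begin{proof}
If $\tau>q/10$, then either $\sigma_n\ge1/2$, or $q\ge1/4$ and $\sigma_n\ge\tau/\kappa\gtrsim1$. So in all cases
\begin{equation}\label{taudet}
\tau\le\frac q{10}+C\sigma_1\cdots\sigma_{n+1}.
\end{equation}
Let $r=\sqrt t$, and let $y_0,\dots,y_{n+2}$ be independent random points with law $\pi_{z,t}$. Then
$$\sigma_1\cdots\sigma_{n+1}\le r^{-2n-2}\,\E\,|(y_1-y_0)\wedge\dots\wedge(y_{n+1}-y_0)|^2.$$
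Indeed, project onto the first $n+1$ eigenvectors of $\Sigma$ and condition on $y_0$. The expected square of the determinant is then $(n+1)!$ times the determinant of the matrix of second moments about $y_0$, and this matrix dominates the covariance.

Let $\mathcal F_j$ be the event that $j\ge0$ is the least integer such that all the $n+3$ points lie in $B(z,2^jr)$, and let the plane $L^j$ realize $\beta(z,2^jr)$. The wedge product vanishes for points of $L^j$. So on $\mathcal F_j$ its norm is at most $C(2^jr)^n\sum_l\dist(y_l,L^j)$. On $\mathcal F_j$ with $j\ge1$, some point $y_{l'}$ lies outside $B(z,2^{j-1}r)$. For given $l,l'$, we keep three of the variables, including $y_l$ and $y_{l'}$, and integrate out the others. Since $d\pi_{z,t}=CU^{-1}r^{-n}e^{-|z-y|^2/2t}\,d\mu$, we get
$$U^3\,\sigma_1\cdots\sigma_{n+1}\lesssim\sum_{j\ge0}C^je^{-4^j/8}\,\theta(z,2^jr)^2\,\beta(z,2^jr)^2.$$
By \eqref{amb}, \eqref{taudet} and Lemma \ref{lemheat},
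$$\tfrac12[q]\le t\,(t\cI'-2\cI)'+C\sum_{j\ge0}2^{-j}J(2^{j+1}\sqrt t).$$
Now integrate with respect to $dt/t$ over compact intervals, and use the last assertion of Lemma \ref{lemheat}.
\end{proof}

\subsection{The balls which are not flat}

Define $\wt\beta(x,r)$ like $\beta(x,r)$, but using only planes through $x$, and set
$$\varrho(x,r)^2=r^{-d}\int_{B(x,r)}(U^2q)(z,r^2)\,dz+\wt\beta(x,2r)^2\,\theta(x,2r).$$
Since $r^{-d}\mu(B(z,r))\lesssim P(z,r^2)$, the $\mu$-integral of the first term is at most $C[q](r^2)$. If $x\in B(z,r)$ and $L$ realizes $\beta(z,3r)$, then
$$\wt\beta(x,2r)^2\lesssim\beta(z,3r)^2+\theta(z,3r)\,r^{-2}\dist(x,L)^2.$$
So the integral of the second term over $B(z,r)$ is at most $Cr^n\theta(z,3r)^2\beta(z,3r)^2$. Integrating in $z$, and using \eqref{amb} and Lemma \ref{lemq}, we obtain
\begin{equation}\label{rho}
\int\!\!\int_0^\infty\varrho(x,r)^2\,\frac{dr}r\,d\mu(x)\lesssim\cJ^*.
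\end{equation}

For $x\in\supp\mu$, we say that $(x,r)$ is \emph{dominant} if $u(x,2^jr)\le2^ju(x,r)$ for all $j\ge0$. This is a simple form of the domination from above used in \cite{JN}.

\begin{lemma}\label{lemdom}
For every $\ve>0$ there is $\eta=\eta(\ve,n,d)>0$ such that, if $(x,r)$ is dominant and $\varrho(x,r)\le\eta\,u(x,r)$, then $\alpha(x,r)\le\ve$.
\end{lemma}

\begin{proof}
Otherwise there are measures $\mu_k$ for which $(0,1)$ is dominant, $u(0,1)=1$, $\varrho(0,1)\to0$ and $\alpha(0,1)>\ve$. They satisfy $\mu_k(B(0,R))\lesssim R^{n+1}$ for $R\ge1$. So a subsequence converges weakly to a measure $\mu$ with the same growth and with $u_\mu(0,1)=1$, and the functions $P,v,\Sigma$ at $t=1$ converge locally uniformly. For $\mu$ we thus have $q(\cdot,1)=0$ on $B(0,1)$.

As $\tau=0$, $\mu$ is supported on an $n$-plane $L$. As $\sigma_1=\dots=\sigma_n=1$, $\Sigma$ is the orthogonal projection onto the direction of $L$. As $v\cdot\Sigma v=0$, the derivatives of $P(\cdot,1)$ along $L$ vanish on $B(0,1)$, and hence everywhere by analyticity. Convolution with a Gaussian is injective on tempered distributions, so $\mu$ is invariant under translations along $L$. Thus $\mu$ is flat, and $L$ meets $B(0,1)$. By lower semicontinuity $\wt\beta_\mu(0,2)=0$, whence $0\in L$. Now \eqref{cont} gives $\alpha_{\mu_k}(0,1)\to0$, a contradiction.
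\end{proof}

\begin{propo}\label{propJA}
For every finite measure, $\cA(\mu)\lesssim\int(\cM\mu)^2\,d\mu+\cJ(\mu)$.
\end{propo}

\begin{proof}
Fix $x\in\supp\mu$ and $s\in[1,2)$. Write $u^j,\alpha^j,\varrho^j$ for the values of $u,\alpha,\varrho$ at $(x,2^js)$. Suppose that the index $j$ is not dominant, and let $i>j$ be the least index at which $\max_{i\ge j}2^{-i}u^i$ is attained. Then $i$ is dominant, $u^j<2^{j-i}u^i$, and $u^{i-1}<u^i/2$. By Lemma \ref{lemalpha}(a), the last inequality forces $\alpha^i\ge c>0$. So for $\ve<c$, Lemma \ref{lemdom} gives
$$\sum_{j:\,\alpha^j>\ve}(u^j)^2\le2\sum_{i\text{ dominant}:\ \alpha^i>\ve}(u^i)^2\le2\eta^{-2}\sum_i(\varrho^i)^2.$$
Integrating in $s$ and $x$ and using \eqref{rho}, we get $\int_0^\infty N\frac{dr}r\le C(\ve)\cJ^*$. By monotonicity this holds for every $\ve>0$. Since $A(r)+E(r)\lesssim\int(\cM\mu)^2\,d\mu$, the proposition follows from \eqref{bw} by letting $r_0\to0$.
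\end{proof}

\section{The $\alpha$ coefficients control the square function}\label{sec:AS}

The issue here is that the kernel of $\Delta_\mu$ is not smooth. In \cite{CGLT} it is expanded in wavelets. We use instead a decomposition in polar coordinates, whose pieces have zero integral on every $n$-plane through the center.

\begin{propo}\label{propAS}
For every finite measure, $\cS(\mu)\lesssim\cA(\mu)$.
\end{propo}

\begin{proof}
Take $w(t)=t^2$. Let $h$ be a smooth function on $\R$ such that $h-\one_{(-\infty,0)}$ is supported in $[-1,1]$ and has vanishing moments of orders $0,\dots,n-1$. Then $\psi(\tau)=h(2\tau)-h(\tau)$ has these two properties as well. Fix $R>0$ and put $s_k=2^{-k}R/4$ and $R_k=128s_k$, for $k\ge0$. For $x\in\supp\mu$ and a.e.\ $t\in[R,4R]$,
$$\mu(B(x,t))=\int h\Bigl(\frac{|y-x|-t}{s_0}\Bigr)\,d\mu(y)+\sum_{k\ge0}\Psi_k(x,t),$$
where
$$\Psi_k(x,t)=\int\psi\Bigl(\frac{|y-x|-t}{s_k}\Bigr)\,d\mu(y).$$
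By Lemma \ref{lemalpha}(a), the first term equals $t^nu(x,R_0)\,[\HH^n(B_n(0,1))+O(\alpha(x,R_0))]$. Therefore, if $\|\cdot\|$ is the norm of $L^2([R,4R],dt/R)$,
\begin{equation}\label{rough}
\Bigl(\int_R^{2R}|\Delta(x,t)|^2\,\frac{dt}t\Bigr)^{1/2}\lesssim u(x,R_0)\,\alpha(x,R_0)+R^{-n}\sum_{k\ge0}\|\Psi_k(x,\cdot)\|.
\end{equation}

For $y\in\supp\mu$ set
$$\epsilon_k(x,y)=\min\bigl\{1,\ \alpha(y,R_k)+R^{-1}\dist(x,L(y,R_k))\bigr\}.$$
We claim that
\begin{equation}\label{shell}
|\Psi_k(x,t)|\lesssim\int_{||y-x|-t|\le2s_k}\epsilon_k(x,y)\,d\mu(y).
\end{equation}
Write $s=s_k$. Using a partition of unity on the unit sphere, in the variable $(y-x)/|y-x|$, we split the integrand of $\Psi_k$ as $\sum_l\vphi_l$. Here $\Lip(\vphi_l)\lesssim1/s$, the support $S_l$ of $\vphi_l$ has diameter at most $3s$, and the $s$-neighborhoods $S_l'$ of the sets $S_l$ have bounded overlap. In polar coordinates we see that $\vphi_l$ has zero integral on every $n$-plane through $x$.

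Let $y\in S_l'\cap\supp\mu$ and $L=L(y,R_k)$. Since $|x-y|\approx R$, some $n$-plane through $x$ and $y$ makes an angle $O(\dist(x,L)/R)$ with $L$. So $|\int_L\vphi_l\,d\HH^n|\lesssim s^n\dist(x,L)/R$, and by Lemma \ref{lemalpha}(a),
\begin{equation}\label{piece}
\Bigl|\int\vphi_l\,d\mu\Bigr|\lesssim u(y,R_k)\,s^n\,\epsilon_k(x,y).
\end{equation}
Let $c$ be a small constant. If $\alpha(\cdot,R_k)>c$ on $S_l\cap\supp\mu$, then trivially
\begin{equation}\label{piece2}
\Bigl|\int\vphi_l\,d\mu\Bigr|\lesssim\int_{S_l'}\epsilon_k(x,y)\,d\mu(y).
\end{equation}
Otherwise $\alpha(y_0,R_k)\le c$ for some $y_0\in S_l\cap\supp\mu$, and then $\mu(S_l')\gtrsim u(y_0,R_k)\,s^n$. In this case $|\int\vphi_l\,d\mu|\lesssim\mu(S_l')\,\epsilon_k(x,y)$ for all $y\in S_l'\cap\supp\mu$. Indeed, this is trivial if $\alpha(y,R_k)>c$, and otherwise it follows from \eqref{piece} and Lemma \ref{lemalpha}(c). Averaging in $y$ gives \eqref{piece2} again. Summing over $l$ proves \eqref{shell}.

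By Minkowski's inequality, $\|\Psi_k(x,\cdot)\|\lesssim2^{-k/2}\int_{B(x,5R)}\epsilon_k(x,y)\,d\mu(y)$. If $|x-y|<5R$, then $\mu(B(x,5R))\lesssim u(y,R_0)R^n$. So by Cauchy-Schwarz and Fubini,
$$R^{-2n}\int\|\Psi_k(x,\cdot)\|^2\,d\mu(x)\lesssim2^{-k}\int\frac{u(y,R_0)}{R^n}\int_{B(y,5R)}\epsilon_k(x,y)^2\,d\mu(x)\,d\mu(y).$$
Let $\Xi_k(y)=\sum_{j=0}^ku(y,R_j)\,\alpha(y,R_j)$. For $|x-y|<5R$ we have
$$\epsilon_k(x,y)\lesssim\frac{\dist(x,L(y,R_0))}R+\frac{\Xi_k(y)}{u(y,R_0)}.$$
This is trivial unless the last quotient is small. If it is small, then $u(y,R_j)\approx u(y,R_0)$ for all $j\le k$ by Lemma \ref{lemalpha}(a), and we add the angles given by Lemma \ref{lemalpha}(b). Using Lemma \ref{lemalpha}(a) once more, we conclude that
$$R^{-2n}\int\|\Psi_k(x,\cdot)\|^2\,d\mu(x)\lesssim2^{-k}\int\Xi_k^2\,d\mu\le2^{-k}(k+1)\sum_{j=0}^kA(R_j).$$
Taking norms in $L^2(d\mu\,dR/R)$ in \eqref{rough}, we obtain
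$$\cS(\mu)^{1/2}\lesssim\sum_{k\ge0}2^{-k/2}(k+1)\,\cA(\mu)^{1/2}.\qedhere$$
\end{proof}

Theorem \ref{main1} follows from Propositions \ref{propSA}, \ref{propJA} and \ref{propAS} and Corollary \ref{coroAM}.

\section{Proof of Theorem \ref{main2} and of the corollaries}\label{sec:point}

\subsection{Restriction to a compact set}

Let $\mu$ be a Radon measure, $F\subset\supp\mu$ a compact set, and $\nu=\mu|_F$. Below, cubes belong to one of the $2^d$ lattices and have positive $\nu$-measure, and subcubes are taken in the same lattice. We write $q_Q=\nu(Q)/\mu(Q)$. For $\nu$-a.e.\ $x$, both $q_Q$ and $\nu(B(x,r))/\mu(B(x,r))$ tend to $1$ as $Q\ni x$ and $B(x,r)$ shrink to $x$.

For $x\in\supp\nu$, let $Q(x,r)$ be a cube containing $B(x,4r)$ with side length in $[24r,48r)$, taken from the first lattice which has one. Fix a power of two $C_4$ such that $Q(x,r)\subset B(x,C_4r/2)$.

\begin{lemma}\label{lemrest}
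There are numbers $\kappa_Q\ge0$ with $\sum_{\ell(Q)\le1}\kappa_Q^2\,\nu(Q)<\infty$ such that, for $Q=Q(x,r)$,
$$\Bigl(\frac1r\int_0^{4r}\bigl|\nu(B(x,t))-q_Q\,\mu(B(x,t))\bigr|^2\,dt\Bigr)^{1/2}\lesssim\kappa_Q\,\nu(Q).$$
\end{lemma}

\begin{proof}
Expand $(\one_F-q_Q)\one_Q=\sum_{P\subset Q}d_P$ in martingale differences with respect to $\mu$. Then $\|d_P\|_{L^1(\mu)}=t_P\,\nu(P)$, where
$$t_P=\sum_{P'}\Bigl|\frac{\nu(P')}{\nu(P)}-\frac{\mu(P')}{\mu(P)}\Bigr|$$
and $P'$ runs over all the children of $P$. The integral $\int_{B(x,t)}d_P\,d\mu$ vanishes for $t$ outside an interval of length $\sqrt d\,\ell(P)$. So by Minkowski's inequality, the desired estimate holds with
$$\kappa_Q=\frac1{\nu(Q)}\sum_{P\subset Q}\Bigl(\frac{\ell(P)}{\ell(Q)}\Bigr)^{1/2}t_P\,\nu(P).$$
By Cauchy-Schwarz, $\sum_{Q\subset Q_0}\kappa_Q^2\,\nu(Q)\lesssim\sum_{P\subset Q_0}t_P^2\,\nu(P)$ for every cube $Q_0$. Pinsker's inequality, with the convention $0\log0=0$, gives
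$$\tfrac12\,t_P^2\,\nu(P)\le\sum_{P'}\nu(P')\log q_{P'}-\nu(P)\log q_P.$$
The right side telescopes, and $q_{P'}\le1$. Hence $\sum_{P\subset Q_0}t_P^2\,\nu(P)\le2\nu(Q_0)\log(1/q_{Q_0})$. Only finitely many unit cubes $Q_0$ meet $F$.
\end{proof}

\begin{lemma}\label{lemdelta}
For $x\in\supp\nu$ and $Q=Q(x,r)$ we have $\delta_\nu(x,r)\lesssim\kappa_Q+\delta_\mu(x,C_4r)$.
\end{lemma}

\begin{proof}
We may assume that the right side is small. Then \eqref{deltau} gives $u_\mu(x,r)\approx u_\mu(x,C_4r)\approx\mu(Q)\,r^{-n}$. By Lemma \ref{lemrest},
$$|u_\nu(x,r)-q_Q\,u_\mu(x,r)|+\frac1{r^{n+1}}\int_0^{2r}|\Delta_\nu(x,t)-q_Q\Delta_\mu(x,t)|\,t^n\,dt\lesssim\kappa_Q\,\frac{\nu(Q)}{r^n}.$$
So $u_\nu(x,r)\approx\nu(Q)\,r^{-n}\approx q_Q\,u_\mu(x,C_4r)$, and the lemma follows from the definition of $\delta$.
\end{proof}

\begin{lemma}\label{lembeta}
At $\nu$-a.e.\ point where $\nu$ satisfies condition (b) of Theorem \ref{main2}, so does $\mu$.
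\end{lemma}

\begin{proof}
Fix a lattice, and call a cube \emph{dense} if $\ell(Q)\le1$ and $q_Q\ge1/2$. If $y\notin F$ lies in a dense cube, let $P(y)$ be the smallest one containing it, which exists because $F$ is closed, and let $\ell(y)=\ell(P(y))$. Put $\ell(y)=0$ for all other $y$.

Let $Q$ be dense, $L$ an $n$-plane, and $g=\dist(\cdot,L)$. For $y\in Q\setminus F$ we have $g(y)\le\inf_{P(y)}g+\sqrt d\,\ell(y)$. The set of $y\in Q\setminus F$ with $\inf_{P(y)}g>t$ is covered by the maximal dense subcubes of $Q$ on which $g>t$. So its $\mu$-measure is at most $2\nu(Q\cap\{g>t\})$. It follows that
$$\int_Qg^2\,d\mu\lesssim\int_Qg^2\,d\nu+\eta_Q^2\,\ell(Q)^2\mu(Q),\qquad\text{where }\ \eta_Q^2=\frac1{\mu(Q)}\int_Q\frac{\ell(y)^2}{\ell(Q)^2}\,d\mu(y).$$
Since $\ell(y)\le\ell(Q)$ on each dense cube $Q$, summing a geometric series gives $\sum_{Q\text{ dense}}\eta_Q^2\,\mu(Q)<\infty$. So for $\nu$-a.e.\ $x$, all the small cubes containing $x$ are dense, and the corresponding $\eta_Q^2$ are summable. For such $x$ and small $r$,
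$$\beta_\mu(x,r)^2\,\theta_\mu(x,r)\lesssim\beta_\nu(x,C_4r)^2\,\theta_\nu(x,C_4r)+\eta_{Q(x,r)}^2\,\theta_\nu(x,C_4r)^2.$$
Also $\Theta^*(x,\mu)=\Theta^*(x,\nu)$ $\nu$-a.e., and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main2}}

Up to a null set, the set where (a) holds is a countable union of compact sets $F\subset\supp\mu$ on which the integral in (a) is bounded. Fix one of them, and let $\nu=\mu|_F$ and $w(t)=t^2/(1+t^2)$. By Lemma \ref{lemdelta},
$$w(u_\nu(x,r))\,\delta_\nu(x,r)^2\lesssim\kappa_{Q(x,r)}^2+u_\mu(x,C_4r)^2\,\delta_\mu(x,C_4r)^2.$$
For small $r$ we use Lemma \ref{lemrest} and \eqref{hardy}, and for the remaining $r$ the bound $u_\nu\lesssim\|\nu\|r^{-n}$. We deduce that $\int_0^\infty D(r)\frac{dr}r<\infty$ for the measure $\nu$. By Proposition \ref{propSA}, $\Theta_*(\cdot,\nu)<\infty$ $\nu$-a.e.\ and
$$\int\!\!\int_0^\infty w(u_\nu)\,\alpha_\nu^2\,\frac{dr}r\,d\nu<\infty.$$
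As $\min(t,1)^3\le2w(t)$, Proposition \ref{propAM} shows that the density of $\nu$ exists $\nu$-a.e. It is finite, and it coincides $\nu$-a.e.\ with the density of $\mu$. In particular, for $\nu$-a.e.\ $x$ the function $u_\nu(x,\cdot)$ is bounded, and so $\int_0^\infty u_\nu^2\alpha_\nu^2\frac{dr}r<\infty$. By Lemma \ref{lemalpha}(a), $\nu$ satisfies (b) $\nu$-a.e. By Lemma \ref{lembeta}, $\mu$ satisfies (b) a.e.\ on $F$.

Conversely, up to a null set, the set where (b) holds is a countable union of compact sets $F\subset\supp\mu$ on which $\sup_{r\le1}\theta_\mu(\cdot,r)$ and the integral in (b) are bounded. For $\nu=\mu|_F$, the function $\cM\nu$ is bounded on $F$ and $\cJ(\nu)<\infty$. So $\cS(\nu)<\infty$ by Theorem \ref{main1}. If $Q=Q(x,r)$ and $q_Q\ge1/2$, Lemma \ref{lemrest} gives
$$\int_r^{2r}|\Delta_\mu(x,t)|^2\,\frac{dt}t\lesssim\int_r^{2r}|\Delta_\nu(x,t)|^2\,\frac{dt}t+\kappa_Q^2\,\cM\nu(x)^2.$$
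Summing over the small dyadic values of $r$, we obtain (a) for a.e.\ $x\in F$. \qed

\subsection{Proof of Corollaries \ref{coro1} and \ref{coro2}}

If $\Theta^*>0$ and \eqref{sq} holds a.e., then by Theorem \ref{main2} the density exists and is positive and finite a.e. So $\mu$ is $n$-rectifiable by Preiss' theorem. The converse is contained in the theorem of \cite{TT}. If $\mu=\HH^n|_E$ with $\HH^n(E)<\infty$, then $\Theta^*>0$ a.e.\ automatically \cite[Theorem 6.2]{Ma}. This proves Corollary \ref{coro1}.

In Corollary \ref{coro2}, the equivalence of (a) and (b) follows by applying Theorem \ref{main1} to $\mu|_Q$. To derive the growth condition from (a), note that $\cM(\mu|_Q)\gtrsim\mu(Q)/\ell(Q)^n$ on $Q$. That (b) implies (c) is proved in \cite{Gi}, and the converse in \cite{JNT}. For $n=d-1$, it is shown in \cite{DT} that the boundedness of the Riesz transform is equivalent to (c). It is also shown there that a compact set is non-removable for Lipschitz harmonic functions if and only if it supports a non-zero measure $\nu$ with $\cM\nu$ bounded and $\cJ(\nu)<\infty$. Such a measure satisfies \eqref{sq} a.e.\ by Theorem \ref{main1}. Conversely, if $\mu\ne0$ satisfies \eqref{sq} a.e., then by Theorem \ref{main2} its restriction to a suitable compact set is such a measure. \qed

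\end{document}
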